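\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Le}[Th]{Lemma}
\newtheorem{Pro}[Th]{Proposition}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ntr}{\overline{\operatorname{tr}}\,}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\cX}{\mathcal X}
\newcommand{\cE}{\mathcal E}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\let\a=\alpha \let\e=\varepsilon \let\l=\lambda \let\s=\sigma

\begin{document}
\title{Aldous' spectral gap theorem for the whole spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Caputo, Liggett and Richthammer proved that, on any weighted graph, the smallest nonzero eigenvalue of the interchange process comes from the random walk. We show that the random walk is extremal for the whole spectrum. If the number $n$ of vertices exceeds an absolute constant, then the average of any convex nonincreasing function over the eigenvalues in a nontrivial irreducible representation is largest for the standard representation. In particular, the normalized heat traces are ordered at all times. This fails for $n=4$, and convexity cannot be dropped for any $n\ge4$. For every $n$ we prove the inequality for convex nondecreasing functions of the relaxation times. The proofs combine a recursion for the Green operator with bounds on the number of sets left invariant by the process.
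\end{abstract}
\maketitle

\section{Introduction}

The spectral gap describes a reversible Markov chain at large times. Return probabilities at finite times and mean hitting times involve all its eigenvalues. We extend the comparison between the interchange process and the random walk to quantities of this kind. For background on representations of the symmetric group we refer to \cite{Sagan}.

\subsection{Random walk and interchange process on a weighted graph}
Let $G$ be a weighted graph on a set $V$ of $n\ge2$ vertices, with conductances $c_{xy}\ge0$. We always assume that the edges with $c_{xy}>0$ form a connected graph. Let $\cX_V$ be the symmetric group on $V$, and $\tau_{xy}$ the transposition of $x$ and $y$. For an orthogonal representation $R$ of $\cX_V$ put
$$L_R(G)=\sum_{\{x,y\}}c_{xy}\big(I-R(\tau_{xy})\big).$$
This operator is positive definite if $R$ has no nonzero invariant vector.

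The generator of the interchange process is $-L_R$ for the regular representation. It splits into blocks $-L_\a$, indexed by the partitions $\a$ of $n$. We write $d_\a$ for the dimension, $\chi_\a$ for the character, and
$$\l_1(\a)\le\dots\le\l_{d_\a}(\a)$$
for the eigenvalues of $L_\a$. The partition $(n)$ gives the eigenvalue $0$. The partition $(n-1,1)$ gives the standard representation on
$$H_V=\Big\{u\in\R^V:\sum_xu_x=0\Big\}.$$
Its block, denoted by $L=L(G)$, is the graph Laplacian restricted to $H_V$. The eigenvalues $\l_1\le\dots\le\l_{n-1}$ of $L$ are the nonzero eigenvalues of the random walk. Aldous' conjecture, proved in \cite{CLR}, states that
\begin{equation}\label{aldous}
\l_1(\a)\ge\l_1\qquad\text{for all }\a\ne(n).
\end{equation}

\subsection{Main results}
We compare the empirical distributions of the eigenvalues.

\begin{Th}\label{main}
There is an absolute constant $n_0$ with the following property. For every weighted graph on $n\ge n_0$ vertices, every $\a\neq(n)$ and every convex nonincreasing $\phi:(0,\infty)\to\R$,
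\begin{equation}\label{order}
\frac1{d_\a}\sum_{j=1}^{d_\a}\phi\big(\l_j(\a)\big)\le\frac1{n-1}\sum_{j=1}^{n-1}\phi(\l_j).
\end{equation}
\end{Th}

The choice $\phi(\l)=(\l_1-\l)_+$ gives \eqref{aldous}. The choice $\phi(\l)=e^{-t\l}$ gives
\begin{equation}\label{heat}
h_\a(t):=\frac{\tr e^{-tL_\a}}{d_\a}\le\frac{\tr e^{-tL}}{n-1}=:h(t)\qquad\text{for all }t\ge0,
\end{equation}
while \eqref{aldous} only compares the decay rates of the two sides as $t\to\infty$. For a smaller class of functions, which still yields \eqref{aldous}, no restriction on $n$ is needed.

\begin{Th}\label{relax}
For every weighted graph on $n\ge2$ vertices and every $\a\ne(n)$, inequality \eqref{order} holds whenever $\phi(\l)=\psi(1/\l)$ with $\psi$ convex and nondecreasing. In particular, it holds for $\phi(\l)=\l^{-p}$ with $p\ge1$, and \eqref{heat} holds for $t\ge2/\l_1$.
\end{Th}

Section \ref{limits} shows that the hypotheses cannot simply be removed. For $n=4$, inequality \eqref{heat} can fail, and so can \eqref{order} with $\phi(\l)=\l^{-p}$ for each $0<p<1$. For every $n\ge4$, inequality \eqref{order} can fail if $\phi$ is only nonincreasing. We expect Theorem \ref{main} to hold with $n_0=5$, but we have not proved this; the value of $n_0$ given by our argument is very large.

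The recursive approach to \eqref{aldous} goes back to Handjani and Jungreis \cite{HJ}. Network reduction was brought in by \cite{CLR} and, independently, by Dieker \cite{Dieker}, who also observed that the random walk spectra interlace under it. The proof was completed by the octopus inequality of \cite{CLR}.

Later extensions mostly concern the lowest eigenvalue of each block. Alon and Kozma \cite{AK1} studied the order that these eigenvalues induce on partitions. Alon \cite{Alon} compared them up to constants, and proved that $\l_1(\a)\ge c(n-\a_1)\l_1$ if $\a_1\ge n/2$. Comparisons with the complete graph \cite{AK3,HKS} bound all eigenvalues from below, but in terms of a mixing or relaxation time rather than the rest of the random walk spectrum. Characters were used in \cite{AK2} to express the probabilities of long cycles through the $\l_j$. Gap identities for other dynamics are studied in \cite{AKP,CQS}; we do not address Caputo's conjecture for hypergraphs. We know of no earlier comparison of the form \eqref{order} for general graphs and partitions.

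Theorem \ref{relax} is proved in Section \ref{recu}. We apply the recursion of \cite{CLR} to $L_\a^{-1}$ and average over the vertex that is removed. This works because network reduction acts linearly on $L^{-1}$. The recursion does not give \eqref{heat} at times below $2/\l_1$. For Theorem \ref{main} we show instead that $h_\a$ is essentially at most $h^2$ when $\a$ is not a hook; see Theorem \ref{square}. In Section \ref{convex} we deduce \eqref{order} from this bound, and in Section \ref{secsquare} we prove the bound.

\subsection{Hook diagrams}\label{hooks}
The hook $\a=(n-k,1^k)$, $k\ge1$, corresponds to the $k$-th exterior power of $H_V$. The eigenvalues of $L_\a$ are then the sums
$$\l_{i_1}+\dots+\l_{i_k},\qquad i_1<\dots<i_k;$$
see \cite{Bacher} or \cite[Section 1.4]{CLR}. If $\phi$ is nonincreasing, its value at such a sum is at most $\frac1k\sum_m\phi(\l_{i_m})$. Averaging over the index sets proves \eqref{order} for hooks, for every $n$.

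We call $k(\a)=n-\max\{\a_1,\a_1'\}$ the \emph{level} of $\a$, where $\a'$ is the conjugate partition. All partitions of level $0$ or $1$ are hooks. The only other partitions of level $2$ are $(n-2,2)$ and $(2,2,1^{n-4})$, both of dimension $n(n-3)/2$.

\section{A recursion for the Green operator}\label{recu}

\subsection{Network reduction}
Let $n\ge3$, $x\in V$ and $V_x=V\setminus\{x\}$. The reduced graph $G_x$ on $V_x$ has conductances $c_{yz}+c_{xy}c_{xz}/\sum_wc_{xw}$, and is again connected. Put $\cE_G(g)=\sum_{\{y,z\}}c_{yz}(g_y-g_z)^2$. We use two results from \cite[Lemma 2.2 and Theorem 2.3]{CLR}. The first is
\begin{equation}\label{schur}
\min_{g_x\in\R}\cE_G(g)=\cE_{G_x}(g|_{V_x}).
\end{equation}
The second is the octopus inequality: for every representation $R$, with restriction $R_x$ to $\cX_{V_x}$,
\begin{equation}\label{octopus}
L_R(G)\ge L_{R_x}(G_x).
\end{equation}

We identify $H_{V_x}$ with $\{u\in H_V:u_x=0\}$. If $A$ is a symmetric operator on $H_V$, then $A_x$ denotes its compression to $H_{V_x}$. We write $\ntr$ for the trace divided by the dimension.

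\begin{Le}\label{compress}
We have $L(G_x)^{-1}=(L(G)^{-1})_x$, and hence $\l_1(G_x)\ge\l_1(G)$. Moreover, $\frac1n\sum_x\ntr A_x=\ntr A$ for every $A$.
\end{Le}

\begin{proof}
For $u\in H_{V_x}$,
$$\langle u,L(G)^{-1}u\rangle=\max_{g\in\R^V}\big\{2\langle u,g\rangle-\cE_G(g)\big\}.$$
The term $\langle u,g\rangle$ does not involve $g_x$. Maximizing over $g_x$ first and using \eqref{schur}, we obtain $\langle u,L(G_x)^{-1}u\rangle$.

Let $w_x=\delta_x-\frac1n\mathbf 1$. This vector spans the orthogonal complement of $H_{V_x}$ in $H_V$, and $|w_x|^2=\frac{n-1}n$. Thus
$$\tr A_x=\tr A-\tfrac n{n-1}\langle w_x,Aw_x\rangle.$$
Since $\sum_xw_xw_x^t$ is the identity on $H_V$, the average of $\tr A_x$ over $x$ is $\frac{n-2}{n-1}\tr A$.
\end{proof}

\subsection{An operator inequality}
The next result bounds the Green operator in any representation by a linear image of the Green operator of the random walk.

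\begin{Pro}\label{green}
Let $R$ be an orthogonal representation of $\cX_V$ with no nonzero invariant vector. There is a linear map $\Psi_R$, from symmetric operators on $H_V$ to symmetric operators on $R$, such that
\begin{enumerate}
\item $\Psi_R(I)=I$, and $\Psi_R(A)\ge0$ whenever $A\ge0$;
\item $\ntr\Psi_R(A)=\ntr A$;
\item $L_R(G)^{-1}\le\Psi_R\big(L(G)^{-1}\big)$ for every weighted graph $G$ on $V$.
\end{enumerate}
\end{Pro}

\begin{proof}
We use induction on $n$. The three properties are preserved by direct sums, so we may assume that $R$ is irreducible. If $R$ is the standard representation, we take the identity map. This covers $n=2$. Otherwise, the branching rule shows that no restriction $R_x$ has a nonzero invariant vector, and we define
$$\Psi_R(A)=\frac1n\sum_{x\in V}\Psi_{R_x}(A_x).$$
Property (1) is inherited, and (2) follows from Lemma \ref{compress}. Inversion reverses the order of positive definite operators. So \eqref{octopus}, the induction hypothesis and Lemma \ref{compress} give
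$$L_R(G)^{-1}\le L_{R_x}(G_x)^{-1}\le\Psi_{R_x}\big((L(G)^{-1})_x\big)$$
for each $x$. Averaging over $x$ proves (3).
\end{proof}

\subsection{Proof of Theorem \ref{relax}}
Let $(u_i)$ and $(e_j)$ be orthonormal eigenbases of $L$ and $L_\a$, and put $m_{ji}=\langle e_j,\Psi_\a(u_iu_i^t)e_j\rangle$. By Proposition \ref{green},
$$m_{ji}\ge0,\qquad\sum_im_{ji}=1,\qquad\sum_jm_{ji}=\frac{d_\a}{n-1},\qquad\frac1{\l_j(\a)}\le\sum_i\frac{m_{ji}}{\l_i}.$$
Jensen's inequality gives $\psi(1/\l_j(\a))\le\sum_im_{ji}\psi(1/\l_i)$. Summing over $j$ yields \eqref{order}.

The function $r\mapsto e^{-t/r}$ is increasing and convex on $(0,t/2]$. If $t\ge2/\l_1$, this interval contains all the numbers $1/\l_i$ and $1/\l_j(\a)$. Extending the function linearly beyond $t/2$, we obtain \eqref{heat}. \qed

\section{From heat traces to convex functions}\label{convex}

\subsection{Heat trace estimates}
The main ingredient for Theorem \ref{main} is the following result, whose proof is given in Section \ref{secsquare}.

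\begin{Th}\label{square}
There are an absolute constant $C_0$ and, for each $\e\in(0,1)$, an integer $n_1(\e)$ with the following property. For every weighted graph, every $t>0$ and every $\a$ of level $k\ge2$,
\begin{align}
1-h_\a(t)&\ge(1-\e)\big(1-h(t)^2\big)\qquad\text{if }n\ge n_1(\e),\label{sq1}\\
h_\a(t)&\le C_0\big(h(t)+1/n\big)^{\min\{k,3\}}.\label{sq2}
\end{align}
\end{Th}

Because of the term $1/n$, these estimates are too weak near $\l_1$ when $k=2$. We treat that situation separately.

\subsection{Diagrams of level two}
Let $p_t(x,y)$ be the transition probabilities of the random walk, and let $G^t$ be the graph with conductances $p_t(x,y)$, $x\ne y$. Hermon, Kozma and Salez \cite[Proposition 3]{HKS} deduced from the octopus inequality that
\begin{equation}\label{hks}
L_R(G^t)\le t\,L_R(G)\qquad\text{for all $R$ and all }t>0.
\end{equation}
Following Alon \cite{Alon}, we apply the random walk inequality on $G^t$ to one particle at a time. The next lemma makes the resulting error small enough for two particles.

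\begin{Le}\label{quad}
Let $\beta=1/\sqrt8$. If $a,u\in\R^m$ and $|a|\le1/2$, then
$$\sum_ia_iu_i^2\le\langle a,u\rangle^2+\beta|u|^2.$$
\end{Le}

\begin{proof}
We may assume that $\eta:=a_1-\beta>0$, since the claim is clear if all $a_i\le\beta$. Let $a',u'$ be the vectors with the first coordinate removed. From $a_1^2+|a'|^2\le2\beta^2$ we get $a_1+|a'|\le2\beta$, that is, $|a'|\le\beta-\eta$. Hence
$$\sum_i(a_i-\beta)u_i^2\le\eta\,(u_1^2-|u'|^2).$$
If $|u'|\ge|u_1|$ we are done. Otherwise $a_1|u_1|\ge|a'||u'|$, and
$$\langle a,u\rangle^2\ge\big(a_1|u_1|-|a'||u'|\big)^2\ge(a_1^2-|a'|^2)(u_1^2-|u'|^2).$$
Finally, $a_1^2-|a'|^2\ge(\beta+\eta)^2-(\beta-\eta)^2=4\beta\eta\ge\eta$.
\end{proof}

\begin{Pro}\label{two}
Let $n\ge1000$, and let $\a$ be $(n-2,2)$ or $(2,2,1^{n-4})$. Then at most two eigenvalues of $L_\a$ are smaller than $1.002\,\l_1$.
\end{Pro}

\begin{proof}
Consider first $\a=(2,2,1^{n-4})$. Reduce $G$ repeatedly to a graph $G'$ on four vertices. Then $\l_1(G')\ge\l_1$ by Lemma \ref{compress}, and $L_\a(G)\ge L_\a(G')$ by \eqref{octopus}. The restriction of $\a$ to these four vertices consists of one copy of $(2,2)$, which has dimension two, and copies of $(2,1,1)$ and $(1^4)$. By Section \ref{hooks}, the eigenvalues on the latter are at least $2\l_1$. The claim follows from the min-max principle.

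Now let $\a=(n-2,2)$, and rescale so that $\l_1=1$. We realize $\a$ on the symmetric matrices $v$ with zero diagonal and zero row sums, with $\|v\|^2=\sum_{x,y}v_{xy}^2$. Write $P=(p_{xy})$ for the matrix $p_1$. By \eqref{hks},
\begin{equation}\label{rows}
\langle v,L_\a(G)v\rangle\ge\langle v,L_\a(G^1)v\rangle=2\sum_z\sum_{\{x,y\}\not\ni z}p_{xy}(v_{xz}-v_{yz})^2.
\end{equation}
Put $r=e^{-1}$ and $P_0=P-\frac1n\mathbf 1\mathbf 1^t$. Then $0\le P_0\le rI$, so that $D:=rI-P_0$ also satisfies $0\le D\le rI$.

Fix $z$, let $u_x=v_{xz}$, and let $a_x=P_0(x,z)$ for $x\ne z$, with $a_z=0$. Since $u\in H_V$ and $u_z=0$, the inner sum in \eqref{rows} equals
\begin{equation}\label{row}
\langle u,(I-P)u\rangle-\sum_xp_{xz}u_x^2=\Big(1-r-\frac1n\Big)|u|^2+\langle u,Du\rangle-\sum_xa_xu_x^2.
\end{equation}
The Cauchy--Schwarz inequality for $D$ gives
$$\langle a,u\rangle^2=\langle u,D\delta_z\rangle^2\le r\langle u,Du\rangle.$$
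The $(z,z)$ entry of the inequality $P_0^2\le rP_0$ gives
$$|a|^2\le P_0(z,z)\big(r-P_0(z,z)\big)\le r^2/4.$$
By Lemma \ref{quad} applied to $a/r$, the expression \eqref{row} is at least $(1-r-r\beta-1/n)|u|^2$. As $r(1+\beta)<0.498$, summing over $z$ gives $\l_1(\a)\ge1.004-2/n\ge1.002$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
By Section \ref{hooks} we may assume that $\a$ is not a hook, so its level $k$ is at least $2$. On any finite set, a convex nonincreasing function agrees with a constant plus a nonnegative combination of functions $(E-\l)_+$, $E>0$. After rescaling the conductances, it is therefore enough to prove that $\Delta_\a\le\Delta$, where
$$\Delta_\a=\ntr(I-L_\a)_+,\qquad\Delta=\ntr(I-L)_+.$$
By convexity, $e^{-t\l}\le e^{-t}+(1-e^{-t})(1-\l)_+$ for $\l\ge0$. Also $y_+\le e^{y-1}$ for all real $y$. Thus, for every $t>0$,
\begin{equation}\label{chernoff}
h(t)\le\Delta+(1-\Delta)e^{-t},\qquad\Delta_\a\le\frac{e^{t-1}}t\,h_\a(t).
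\end{equation}

Set $\delta=10^{-3}$ and $B=2+1/\delta$. Choose $\Delta_0>0$ such that $B\Delta_0\le1$ and $\log(1/\Delta_0)\ge C_0B^2$. Let $\e=\Delta_0^2/10$, and let $n\ge n_0:=\max\{n_1(\e),1000,27C_0\}$. There are four cases.

\smallskip\noindent(a) $\Delta\ge1/2$. Take $t=1$, and put $m=1-\Delta$ and $\kappa=1-e^{-1}$. Then $h(1)\le1-\kappa m$. By \eqref{chernoff} and \eqref{sq1},
$$1-\Delta_\a\ge1-h_\a(1)\ge(1-\e)\,\kappa(2-\kappa m)\,m\ge1.06\,(1-\e)\,m\ge1-\Delta.$$

\smallskip\noindent(b) $\Delta_0\le\Delta<1/2$. Take $t=\log(2/\Delta)>1$, so that $h(t)\le\Delta(3-\Delta)/2$. Since \eqref{sq1} implies $h_\a\le h^2+\e$, we obtain
$$\Delta_\a\le\frac{(3-\Delta)^2}{2e\log(2/\Delta)}\,\Delta+\frac\e\Delta.$$
The first fraction is increasing on $(0,1/2]$, because its logarithmic derivative is $\frac1{\Delta\log(2/\Delta)}-\frac2{3-\Delta}>0$. Its value at $1/2$ is less than $0.83$. Hence $\Delta_\a\le0.93\,\Delta$.

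\smallskip\noindent(c) $\delta/n\le\Delta<\Delta_0$. Take $t=\log(1/\Delta)$. Then $h(t)+1/n\le B\Delta\le1$, and \eqref{sq2} gives
$$\Delta_\a\le\frac{C_0B^2\Delta^2}{\Delta\log(1/\Delta)}\le\Delta.$$

\smallskip\noindent(d) $\Delta<\delta/n$. Since $(1-\l_1)_+\le(n-1)\Delta$, we have $\l_1>1-\delta$. We claim that the proportion of eigenvalues of $L_\a$ below $1$ is at most $1/(n-1)$.

If $k=2$, then $1.002\,\l_1>1$, and Proposition \ref{two} bounds this proportion by $4/(n(n-3))$. If $k\ge3$, take $t=\log n$. Then $h(t)\le2/n$, and by \eqref{sq2} the proportion is at most $e^th_\a(t)\le27C_0/n^2\le1/n$. This proves the claim. Together with \eqref{aldous}, it yields
$$\Delta_\a\le\frac{(1-\l_1)_+}{n-1}\le\Delta.\eqno\qed$$

\section{Proof of the heat trace estimates}\label{secsquare}

Fix $t>0$ and drop it from the notation. Let $\s$ be the product of the transpositions applied by the interchange process up to time $t$. Then $e^{-tL_R}=\E R(\s)$ for every $R$, so that
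$$h_\a=\E\chi_\a(\s)/d_\a.$$
Let $f$ be the number of fixed points of $\s$, and let $s=n-f$. With $P=(p_{xy})=p_t$ we have
$$\E f=\tr P=1+(n-1)h.$$

We use two known results. The first is Liggett's correlation inequality for the symmetric exclusion process \cite[Chapter VIII, Proposition 1.7]{Liggett}: for all $A,S\subset V$,
\begin{equation}\label{liggett}
\PP\big(\s(A)\subset S\big)\le\prod_{x\in A}\sum_{y\in S}p_{xy}.
\end{equation}
The second is Roichman's character bound \cite{Roichman}: there are absolute constants $b>0$ and $q\in(0,1)$ such that, for $n>4$, every $\a$ of level $k$ and every permutation $\s$ moving $s$ points satisfy
\begin{equation}\label{roichman}
|\chi_\a(\s)|/d_\a\le\max\{1-k/n,\,q\}^{bs}.
\end{equation}

\subsection{Invariant sets}
Let $\pi_k=\PP(\s(S)=S)$, where $S$ is a uniformly chosen $k$-subset of $V$, independent of $\s$.

\begin{Le}\label{sets}
We have $\Var f\le4\,\E s$. Moreover, there is an absolute constant $C$ such that
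$$\pi_k\le C(h+k/n)^j\qquad\text{for }n\ge24\text{ and }1\le j\le\min\{k,6\}.$$
\end{Le}

\begin{proof}
Applying \eqref{liggett} with $A=S=\{x,y\}$ gives
\begin{align*}
\E f(f-1)&\le\sum_{x\ne y}(p_{xx}+p_{xy})(p_{yy}+p_{xy})\\
&=(\E f)^2-\sum_xp_{xx}^2+2\sum_xp_{xx}(1-p_{xx})+\sum_{x\ne y}p_{xy}^2.
\end{align*}
Hence $\Var f\le3\sum_xp_{xx}(1-p_{xx})+\sum_{x\ne y}p_{xy}^2\le4\sum_x(1-p_{xx})=4\,\E s$.

For the second bound, list $S$ in random order as $X_1,\dots,X_k$, and write $[j]=\{1,\dots,j\}$. By \eqref{liggett} with $A=\{X_1,\dots,X_j\}$,
$$\pi_k\le\sum_{g:[j]\to[k]}\E\prod_{i=1}^jp_{X_iX_{g(i)}}.$$
Fix $g$, and let $J=[j]\cup g([j])$, so that $|J|\le12$. The term indexed by $g$ is at most
$$2^{12}\,n^{-|J|}\sum_{x\in V^J}\prod_{i=1}^jp_{x_ix_{g(i)}}.$$
Draw an arrow from each $i\in[j]$ to $g(i)$. If $i\in[j]$ receives no arrow, summation over $x_i$ gives a factor $1$ and removes $i$ and its arrow. Repeating this leaves the cycles of $g$ and $|J|-j$ isolated points. An isolated point contributes a factor $n$. A cycle of length $\ell$ contributes $\tr P^\ell\le\tr P$, as $0\le P\le I$.

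The number of cycles is at most the number of $i$ with $g(i)\le j$, and $\tr P\ge1$. Summing over $g$ therefore gives
$$\pi_k\le2^{12}\,n^{-j}(j\tr P+k)^j\le2^{12}\,7^j\,(h+k/n)^j.\qedhere$$
\end{proof}

\subsection{Characters}
Suppose that $\a_1=n-k$, and let $\bar\a=(\a_2,\a_3,\dots)$, a partition of $k$. Let $M$ be the representation induced from the Young subgroup of type $(n-k,k)$ by the trivial representation of the first factor and $\bar\a$ on the second. Then $\dim M=\binom nkd_{\bar\a}$, and
\begin{equation}\label{induced}
\chi_M(\s)=\sum_{|S|=k,\ \s(S)=S}\chi_{\bar\a}(\s|_S).
\end{equation}
By Pieri's rule, $M=\a\oplus M'$, where $M'$ is a sum of distinct irreducible representations whose first rows are longer than $n-k$. If $k\le n/4$, the hook length formula gives
\begin{equation}\label{dim}
\frac{\dim M}{d_\a}=\prod_{j=1}^k\Big(1+\frac{\bar\a_j'}{n-k-j+1}\Big)\le\exp\Big(\frac k{n-2k+1}\Big)\le2.
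\end{equation}

\begin{Le}\label{char}
Let $\e\in(0,1)$. If $n$ is large enough in terms of $\e$, then for every $\a$ of level $k\ge2$ and every permutation $\s$,
$$1-|\chi_\a(\s)|/d_\a\ge(1-\e)\big(1-(f/n)^2\big).$$
\end{Le}

\begin{proof}
Write $y=s/n$. Choose $K$ such that $bK\ge3$ and $e^{-bK/2}\le\e$.

Suppose first that $k\ge K$. For large $n$, \eqref{roichman} gives $|\chi_\a(\s)|/d_\a\le e^{-bKy}$. This is at most $(1-y)^2$ if $y\le1/2$, and at most $\e$ if $y>1/2$. The claim follows in both cases.

Now suppose that $2\le k<K$; the implied constants below depend only on $K$. Since $|\chi_\a|=|\chi_{\a'}|$, we may assume that $\a_1=n-k$. An invariant set either consists of fixed points, or contains two distinct points $x$ and $\s(x)$. Thus \eqref{induced} gives
$$\chi_M(\s)=d_{\bar\a}\binom fk+O(sn^{k-2}).$$
The representation $M'$ has $O(1)$ irreducible components. Each of them occurs in the permutation representation on $(k-1)$-tuples of distinct vertices. In that representation $I-\s$ has trace at most $(k-1)sn^{k-2}$, and its trace on each irreducible component is nonnegative. Hence $\dim M'-\chi_{M'}(\s)=O(sn^{k-2})$. It follows that
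$$d_\a-\chi_\a(\s)=d_{\bar\a}\Big[\binom nk-\binom fk\Big]+O(sn^{k-2})=d_{\bar\a}\,\frac{n^k-f^k}{k!}+O(sn^{k-2}).$$
By \eqref{dim}, $d_\a=d_{\bar\a}\,n^k(1+O(1/n))/k!$. Dividing, we find
$$\chi_\a(\s)/d_\a=(1-y)^k+O(y/n).$$
Since $k\ge2$ and $y\le1-(1-y)^2$, the claim holds for large $n$.
\end{proof}

\subsection{Proof of Theorem \ref{square}}
Let $\bar y=\E s/n=\frac{n-1}n(1-h)$. By Lemma \ref{sets},
$$1-\E(f/n)^2\ge\bar y(2-\bar y)-\frac{4\bar y}n\ge\Big(1-\frac5n\Big)(1-h^2).$$
Taking expectations in Lemma \ref{char}, with $\e/2$ in place of $\e$, proves \eqref{sq1}.

In proving \eqref{sq2} we may assume that $n$ is large, because $h_\a\le1$. We let $C$ denote absolute constants.

Suppose first that $k\le\sqrt n$. If $\a_1=n-k$, then $\a$ is a component of $M$. If $\a_1'=n-k$, then $\a$ is a component of the tensor product of the sign with the representation $M$ built from $\a'$. The heat trace is nonnegative on every component. So in both cases \eqref{induced} and \eqref{dim} give
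$$h_\a\le\frac{\E|\chi_M(\s)|}{d_\a}\le\frac{\dim M}{d_\a}\,\pi_k\le2\pi_k.$$
For $k\le5$, Lemma \ref{sets} with $j=\min\{k,3\}$ yields \eqref{sq2}. For $6\le k\le\sqrt n$, the same lemma with $j=6$ yields
$$h_\a\le C(h+n^{-1/2})^6\le C(h+1/n)^3.$$

Suppose finally that $k>\sqrt n$. For large $n$, \eqref{roichman} gives $|\chi_\a(\s)|/d_\a\le e^{-bs/\sqrt n}$. If $f>n/2$, then at least a fraction $1/64$ of the $3$-subsets of $V$ consist of fixed points. Therefore
$$h_\a\le e^{-b\sqrt n/2}+\PP(f>n/2)\le Cn^{-3}+64\,\pi_3\le C(h+1/n)^3,$$
again by Lemma \ref{sets}. \qed

\section{Related Markov chains and counterexamples}\label{limits}

\subsection{Related Markov chains}
Let $\cX_V$ act transitively on a finite set $S$ with $|S|\ge2$, and consider the chain on $S$ that applies $\tau_{xy}$ at rate $c_{xy}$. This includes the interchange process and the exclusion, colored exclusion, cycle and matching processes of \cite[Section 4]{CLR}. The functions of mean zero on $S$ form a sum of nontrivial irreducible representations. Hence Theorems \ref{main} and \ref{relax} hold for the $|S|-1$ nonzero eigenvalues of the chain.

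For example, let $Q_t$ be its transition matrix. If $n\ge n_0$, then
$$\frac{\sum_{\zeta\in S}Q_t(\zeta,\zeta)-1}{|S|-1}\le\frac{\sum_{x\in V}p_t(x,x)-1}{n-1}\qquad\text{for all }t\ge0.$$
Next, let $T$ be the expected time to hit a uniformly chosen state. It equals the sum of the reciprocals of the nonzero eigenvalues. If $T^{RW}$ is the same quantity for the random walk, then for every $n$,
$$\frac T{|S|-1}\le\frac{T^{RW}}{n-1}.$$

\subsection{Four vertices}
Let $G$ be the path with $c_{12}=c_{34}=1$ and $c_{23}=\e$, and let $\a=(2,2)$. In this representation $\tau_{12}$ and $\tau_{34}$ act as the same reflection, and $\tau_{23}$ as a reflection whose axis makes an angle $\pi/3$ with the first. First order perturbation theory shows that, as $\e\to0$,
$$(\l_1,\l_2,\l_3)\sim(\e,2,2),\qquad\big(\l_1(\a),\l_2(\a)\big)\sim\big(\tfrac32\e,4\big).$$
Thus $h_\a(1)\to\frac12(1+e^{-4})$, which exceeds $\lim h(1)=\frac13(1+2e^{-2})$. So \eqref{heat} fails for small $\e$.

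For $\phi(\l)=\l^{-p}$ with $p>0$, the ratio of the left side of \eqref{order} to the right side tends to $(3/2)^{1-p}$. Hence the range $p\ge1$ in Theorem \ref{relax} cannot be extended to any $p\in(0,1)$.

\subsection{Stars}
Let $G$ be the star on $n\ge4$ vertices with unit conductances. The eigenvalues of $L_\a$ are the numbers $n-1-(j-i)$, where $(i,j)$ ranges over the removable boxes of $\a$; see \cite{FOW}. Thus $\l_{n-1}=n$, while all eigenvalues for $\a=(n-2,2)$ are at most $n-1$. Let $\phi$ be the indicator function of $(0,n)$. The left side of \eqref{order} is then $1$, and the right side is $(n-2)/(n-1)$. So the order in Theorem \ref{main} cannot be replaced by stochastic domination.

\end{document}
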